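\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\Res}{Res}

\title{Rank one orbit closures in hyperelliptic loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{32G15, 37D40, 14H15}

\begin{document}

\begin{abstract}
We classify the rank one $\mathrm{GL}(2,\bR)$ orbit closures in hyperelliptic components of strata of quadratic differentials: they consist of covers of Veech surfaces or of genus two eigenforms. Apart from the enumeration of closed orbits, this finishes the classification of orbit closures in these components. The rank one classification extends to several other infinite families of genus zero strata. In an arbitrary hyperelliptic locus, we show that a primitive rank one orbit closure has dimension at most three and that, in genus at least three, every algebraically primitive surface is Veech.
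\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A \emph{translation surface} $(X,\omega)$ is a compact Riemann surface with a nonzero holomorphic one-form. It is \emph{primitive} if $\omega$ is not the pullback of a one-form under a map of degree greater than one, and \emph{Veech} if its $\mathrm{GL}(2,\bR)$ orbit is closed in its stratum. By Eskin-Mirzakhani \cite{EM}, Eskin-Mirzakhani-Mohammadi \cite{EMM}, and Filip \cite{FiSplit}, the closure $\cM$ of any orbit is a subvariety that is linear in period coordinates. Its \emph{rank} is half the dimension of the projection of its tangent space to absolute cohomology, and its \emph{rel} is the dimension of the kernel of this projection. The smallest field over which its linear equations are defined is denoted $\bk(\cM)$.

Closed orbits are the orbit closures of rank one and rel zero. Rel can be added to them by taking covers with moving branch points. Calta \cite{Ca} and McMullen \cite{Mc03} found rank one orbit closures with rel that do not arise this way, namely the loci in $\cH(1,1)$ of eigenforms for real multiplication. We will show that, in hyperelliptic components, these two constructions account for everything. The main theorem is the following; tori count as Veech surfaces and covers may have degree one.

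\begin{thm}\label{T:Main}
Let $(S,q)$ belong to a hyperelliptic component of a stratum of quadratic differentials, or to a genus zero stratum with at most two zeros. Let $(X,\omega)$ be its holonomy double cover. One of the following holds:
\begin{enumerate}
\item $(X,\omega)$ is a translation cover of a Veech surface.
\item $(X,\omega)$ is a translation cover of an eigenform in $\cH(1,1)$.
\item The orbit closure of $(S,q)$ is a full locus of covers of a genus zero stratum.
\end{enumerate}
\end{thm}

Apisa \cite[Theorem 1.5 and Corollary 1.6]{Ap21} proved that the third alternative holds whenever the rank is at least two. Our contribution is the rank one case, which is not treated there.

\begin{cor}\label{C:Main}
In a genus zero stratum with at most two zeros, other than $\cQ(2,-1^6)$, every orbit is closed, is dense, or consists of nontrivial covers.
\end{cor}

\subsection{Rank one orbit closures in genus zero}

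Theorem \ref{T:Main} will be deduced from a result that permits any number of zeros.

\begin{thm}\label{T:GenusZero}
Let $\cQ$ be a genus zero stratum of quadratic differentials satisfying one of the following:
\begin{enumerate}
\item\label{I:Two} All but at most two zeros are simple.
\item\label{I:One} At most one zero has even order.
\item\label{I:None} No zero has order congruent to $2$ modulo $4$.
\end{enumerate}
If the holonomy double cover of a surface in $\cQ$ has a rank one orbit closure, then it covers a Veech surface or an eigenform in $\cH(1,1)$. In case \eqref{I:None} it covers a Veech surface.
\end{thm}

For example, case \eqref{I:Two} applies to the unfolding of any rational polygon in which all but at most two angles are $\frac{\pi}{2}$ or $\frac{3\pi}{2}$.

\subsection{Arbitrary hyperelliptic loci}

The next two results place no condition on the stratum.

\begin{thm}\label{T:Structure}
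Let $(X,\omega)$ be a primitive hyperelliptic translation surface that is not Veech and whose orbit closure $\cM$ has rank one. Set $d=[\bk(\cM):\bQ]$. Then the following hold.
\begin{enumerate}
\item $\cM$ has rel one.
\item Each of the $d-1$ nontrivial Galois conjugates of the tautological plane has Lyapunov exponents $\pm\frac12$.
\item $\omega$ has at least $2(d-1)$ zeros of odd order.
\end{enumerate}
\end{thm}

Say that a surface of genus $g$ with orbit closure $\cM$ is \emph{algebraically primitive} if $[\bk(\cM):\bQ]=g$.

\begin{thm}\label{T:AlgPrim}
Every algebraically primitive hyperelliptic translation surface of genus at least three is Veech.
\end{thm}

We do not enumerate the Veech surfaces in these theorems, and we do not prove Theorem \ref{T:GenusZero} for every genus zero stratum. Its hypotheses enter only in Section \ref{S:Proofs}.

\subsection{Outline of the proof}

Our argument resembles the method by which Apisa \cite[Section 7]{Ap21}, building on Mirzakhani-Wright \cite{MW}, computed the orbit closures of right triangles. That method has two steps. The orthogonality of the flat summands of cohomology under the second fundamental form gives information about the holomorphic one-forms in each summand. The zeros of these forms are then compared with the ramification of a map of spheres. For triangles, a cyclic symmetry makes both steps explicit. We will carry out similar steps with a rel deformation in place of the symmetry.

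In a rel direction the second fundamental form is a sum of residues, and on a hyperelliptic curve its radical can be written down. Together with a degree inequality (Section \ref{S:Degree}), this shows that a Galois conjugate $\omega_\sigma$ of $\omega$ vanishes to roughly half the order of $\omega$, or more, at every zero (Section \ref{S:Rel}). Differentiating twice along rel then produces rational functions on the sphere with a great deal of ramification (Section \ref{S:Wave}).

In Section \ref{S:Proofs} we count ramification to see that all poles of $\omega_\sigma/\omega$ move at the same speed. When they do, the integral of $\omega_\sigma$ solves a wave equation. Using Section \ref{S:Invariant}, this equation turns a relation between leading Taylor coefficients into a relation between entire Taylor series. Section \ref{S:Expansions} forbids such a relation on a primitive surface, and only in genus two does none arise.

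\subsection{History}

\subsubsection*{Rank one orbit closures}
McMullen \cite{Mc07} classified orbit closures in genus two, and constructed further rank one examples from Prym varieties \cite{McPrym}. Apisa \cite{Ap18,Ap19} proved the analogue of Theorem \ref{T:Main} for hyperelliptic components of strata of Abelian differentials, which correspond to genus zero strata with one zero. The paper \cite{Ap19} is the closest predecessor of ours. We do not use it, so we obtain a new proof of its main result.

Ygouf \cite{Yg} treated the genus three strata with two zeros. Winsor \cite{Wi} classified the orbit closures that are saturated by isoperiodic leaves in the Hodge bundle, and Apisa-Aulicino \cite{AA} classified the algebraically primitive ones with a quadratic field of definition. The finiteness theorems of Eskin-Filip-Wright \cite{EFW} apply to every stratum, but do not exclude sporadic examples.

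\subsubsection*{Hodge theory}
The exponent $\frac12$ in $\cH(1,1)$ was computed by Bainbridge \cite{Ba}. Filtering the Hodge bundle by order of vanishing at the zeros is an idea of Yu-Zuo \cite{YZ}, and Eskin-Kontsevich-M\"oller-Zorich \cite{EKMZ} compared degrees of holomorphic bundles with Lyapunov exponents. Section \ref{S:Degree} is in the spirit of these works. The residue formula in Section \ref{S:Rel} is a form of Rauch's variational formula; see Kokotov-Korotkin \cite{KK} and McMullen \cite{McIso}. Lemma \ref{L:Rigid} is an analogue of Pirola's theorem \cite{Pi} that hyperelliptic curves in abelian varieties are rigid.

\subsubsection*{Other ingredients}
Lemma \ref{L:AlgInd} is due to Hrushovski-Itai \cite{HI}; see also Noordman-van der Put-Top \cite{NPT}. Section \ref{S:Invariant} is related to Ygouf's dichotomy \cite{YgDense} between closed and dense rel leaves.

\section{Expansions at the zeros}\label{S:Expansions}

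Until the end of Section \ref{S:Wave}, $\cM$ will be as in Theorem \ref{T:Structure}, and surfaces will have no marked points. The genus $g$ is at least two and the rel is positive. Rank one orbit closures defined over $\bQ$ consist of torus covers, so $d\geq2$. The covers of any given degree form a closed invariant set. Hence every surface with dense orbit in $\cM$, and so almost every surface, is primitive.

Let $J$ be the hyperelliptic involution. For a zero $z$ of $\omega$, let $2\pi n_z$ be its cone angle and let $\pi e_z$ be the cone angle of its image in $X/J$. If $Jz\neq z$, then $e_z=2n_z$. If $Jz=z$, then $e_z=n_z$ is odd. In both cases the quadratic differential on $X/J$ has a zero of order $e_z-2$. Near $z$, set $v=\int_z\omega$. Then $v^{1/n_z}$ is a local coordinate on $X$ and $v^{2/e_z}$ is one on $X/J$.

We replace $\cM$ by a connected finite cover of its normalization that is a manifold, carries a universal curve, and on which the zeros are labelled and the coordinates $v^{1/n_z}$ are chosen. It is quasi-projective by \cite{FiSplit}, and the universal cover of $\mathrm{GL}^+(2,\bR)$ acts on it. Let $\mu$ be the affine probability measure on its unit area locus.

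\begin{defn}
For a holomorphic one-form $\eta$ on $X$, define $c_{z,\alpha}(\eta)$ by
\[ \int_z\eta=\sum_{\alpha\in\frac{1}{n_z}\bZ_{>0}}c_{z,\alpha}(\eta)\,v^\alpha, \]
and set $c_{z,\alpha}=0$ for other positive $\alpha$. A function on $\cM$, or a section $s$ of a bundle built from $H^1(X;\bC)$, has \emph{weight} $\beta\in\bR$ if $s(X,e^\zeta\omega)=e^{-\beta\zeta}s(X,\omega)$ for all $\zeta\in\bC$. For example, $c_{z,\alpha}$ has weight $\alpha$.
\end{defn}

Let $Z$ contain one zero from each $J$-orbit. Let $I$ be the set of pairs $(z,\alpha)$ with $z\in Z$, $0<\alpha<1$, and $n_z\alpha$ an integer, which we require to be odd if $Jz=z$. Let $H^{1,0}_0$ be the orthogonal complement of $\omega$ in the space of holomorphic one-forms.

\begin{lem}\label{L:Coordinates}
The functionals $(c_i)_{i\in I}$ are a basis of the dual of $H^{1,0}_0$. Moreover, the top $g$ Lyapunov exponents of $\cM$ sum to $1+\sum_{(z,\alpha)\in I}\alpha$.
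\end{lem}
\begin{proof}
Each $J$-orbit of zeros contributes half its total multiplicity to $|I|$, so $|I|=g-1$. Every holomorphic one-form $\eta$ is negated by $J$. If $c_i(\eta)=0$ for all $i\in I$, it follows that $\eta/\omega$ has no poles and is constant. This proves the first claim.

By Eskin-Kontsevich-Zorich \cite[Corollary 1]{EKZ}, whose regularity hypothesis holds by Avila-Matheus-Yoccoz \cite{AMY}, the sum of exponents is $\frac14\sum\frac1e$. Here the sum runs over the cone points of $X/J$ of angle $e\pi$ with $e$ odd. There are $4+\sum_{z\in Z}(e_z-2)$ points of angle $\pi$. On the other hand, $z$ contributes $\frac14(e_z-2)$ to $\sum_I\alpha$ if $e_z$ is even, and $\frac14(e_z-2+\frac1{e_z})$ if $e_z$ is odd. The second claim follows.
\end{proof}

We include a proof of the next result for completeness.

\begin{lem}[Hrushovski-Itai \cite{HI}]\label{L:AlgInd}
Let $(X,\omega)$ be primitive of genus at least two. Let $p_1,\dots,p_k$ be distinct holomorphic maps from a disk in the $v$-plane to $X$, with $p_i^*\omega=dv$. Then $(p_1,\dots,p_k)$ has Zariski dense image in $X^k$.
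\end{lem}
\begin{proof}
Take a counterexample with $k$ minimal. Then $k\geq2$, and the Zariski closure $Y$ is an irreducible hypersurface whose projection to any $k-1$ factors is dominant. Let $\omega_i$ be the pullback of $\omega$ to $Y$ from the $i$th factor. Over $\bC(Y)$ there is a unique relation $\sum b_i\omega_i=0$ with $b_1=1$, and no $b_i$ is zero.

The field $\bC(Y)$ embeds in the meromorphic functions on the disk and is preserved by $D=d/dv$. Each $\omega_i$ is closed and $\omega_i(D)=1$, so its Lie derivative along $D$ vanishes. Therefore $\sum(Db_i)\omega_i=0$. Since $Db_1=0$, all $b_i$ are constant.

Through a general point of $Y$ there is a curve on which the last $k-2$ coordinates are constant and the first two are not. Its normalization, with the form $\omega_1$, is a translation cover of both $(X,\omega)$ and $(X,-b_2\omega)$. A primitive quotient of genus at least two is unique (M\"oller \cite[Theorem 2.6]{Mo}), so the two covering maps differ by an automorphism of $X$. As $X$ has finitely many automorphisms, $p_2=\phi\circ p_1$ for one of them. Then $\phi^*\omega=\omega$, so $\phi$ is the identity by primitivity. This is a contradiction.
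\end{proof}

\begin{cor}\label{C:LinInd}
Let $(X,\omega)\in\cM$ be primitive, let $\eta\in H^{1,0}_0$ be nonzero, and let $0<\rho<1$. As $z$ ranges over the zeros with $n_z\rho\in\bZ$, the sequences $(c_{z,\rho+k}(\eta))_{k\geq0}$ are linearly independent.
\end{cor}
\begin{proof}
Fix a small disk in the $v$-plane that is close to the origin and does not contain it, together with a branch of $\log v$. For $j\in\bZ/n_z\bZ$, let $p_{z,j}(v)$ be the point near $z$ with local coordinate $e^{2\pi ij/n_z}v^{1/n_z}$. The function $f=\eta/\omega$ is nonconstant, so the functions $f\circ p_{z,j}$ are linearly independent by Lemma \ref{L:AlgInd}. The claim now follows from
\[ \sum_{k\geq0}(\rho+k)\,c_{z,\rho+k}(\eta)\,v^{\rho+k-1}=\frac1{n_z}\sum_je^{-2\pi ij\rho}f(p_{z,j}(v)). \qedhere\]
\end{proof}

\section{Degrees and weights}\label{S:Degree}

Call a flat real symplectic subbundle $\bV$ of $H^1$ a \emph{summand} if $\bV_\bC=\bV^{1,0}\oplus\bV^{0,1}$. Since $\cM$ has rank one, the tautological plane $\bT=\mathrm{span}(\mathrm{Re}\,\omega,\mathrm{Im}\,\omega)$ is a summand. By Wright \cite{Wr} and Filip \cite{FiSemi}, $\bk(\cM)$ is totally real and the Galois conjugates $\bT^\sigma$, indexed by its $d$ embeddings, are pairwise symplectically orthogonal summands.

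Parametrize the Teichm\"uller disk of a unit area surface by $[\omega_\zeta]=[\omega]+\zeta[\overline\omega]$, where $|\zeta|<1$. The area of $\omega_\zeta$ is $1-|\zeta|^2$. Set $\Delta=(1-|\zeta|^2)^2\partial_\zeta\partial_{\overline\zeta}$. For a summand $\bV$ and a local holomorphic frame $\xi$ of $\det\bV^{1,0}$, set
\[ \kappa_\bV=-\Delta\log\|\xi\|^2,\qquad \deg\bV=\int\kappa_\bV\,d\mu, \]
where $\|\cdot\|$ is the Hodge norm. Note that $\kappa_\bT=1$. By Forni \cite{Fo} and Forni-Matheus-Zorich \cite{FMZ}, $0\leq\kappa_\bV\leq g$ and $\deg\bV$ is the sum of the nonnegative Lyapunov exponents of $\bV$.

A section $s$ is \emph{tame} if $\log^+\|s\|$ is $\mu$-integrable. Let $\delta$ be the length of the shortest saddle connection. The ball of radius $\delta/2$ about a zero is embedded, and integrating $|\eta|^2$ over it gives $|c_{z,\alpha}(\eta)|\leq C\delta^{-\alpha}\|\eta\|$. Since $\mu(\delta<\epsilon)=O(\epsilon^2)$ by the Siegel-Veech formula \cite{EMa}, each $c_{z,\alpha}$ is tame. So is the determinant, on any $\bV^{1,0}$, of a quadratic expression in the $c_{z,\alpha}$ with constant coefficients.

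\begin{prop}\label{P:Degree}
Let $\bV$ be a summand and $m$ a positive integer. Let $s\not\equiv0$ be a tame holomorphic section of $(\det\bV^{1,0})^{-m}$ of weight $\beta$. Then $\beta\geq m\deg\bV$.

If equality holds, then $s$ has no zeros on almost every orbit, and every tame holomorphic section of the same bundle with the same weight is a constant multiple of $s$.
\end{prop}
\begin{proof}
Let $\varphi=\log\|s\|^2$, a rotation invariant function on the unit area locus. On a Teichm\"uller disk,
\[ \varphi(\zeta)=\log\|s(\omega_\zeta)\|^2+\beta\log(1-|\zeta|^2). \]
So on almost every disk, $\Delta\varphi$ is $m\kappa_\bV-\beta$ plus positive masses at the zeros of $s$. Let $A_r$ denote the average over the circle $|\zeta|=r$. By Jensen's formula,
\begin{equation}\label{E:Jensen}
A_r\varphi-\varphi=G_r(m\kappa_\bV-\beta)+N_r .
\end{equation}
Here $G_r$ is integration against a nonnegative radial kernel of finite mass $\gamma_r>0$. The term $N_r$ is nonnegative, and is positive when $s$ has a zero in $|\zeta|<r$. Since $\mu$ is invariant, $A_r$ preserves $\mu$-integrals and $G_r$ multiplies them by $\gamma_r$.

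By tameness, $\varphi_L=\max(\varphi,-L)$ is integrable, so $\int(A_r\varphi_L-\varphi_L)\,d\mu=0$. Moreover,
\[ A_r\varphi_L-\varphi_L\geq\min(0,A_r\varphi-\varphi)\geq-|\beta|\gamma_r. \]
Letting $L\to\infty$, Fatou's lemma and \eqref{E:Jensen} give
\[ \gamma_r(m\deg\bV-\beta)+\int N_r\,d\mu\leq0. \]
This proves the inequality. In the case of equality it shows that, for each $r$, $N_r=0$ almost everywhere.

Suppose that equality holds and that $s'$ is a second section as in the statement, with $s'/s$ nonconstant. Apply what we have shown to $s'-\lambda s$ for each $\lambda\in\bQ(i)$. On almost every disk, the holomorphic function $s'/s$ omits $\bQ(i)$ and so is constant. It has weight zero, so it is constant on almost every orbit. Since $\cM$ is a finite cover of an orbit closure, one such orbit is somewhere dense. Hence $s'/s$ is constant, a contradiction.
\end{proof}

\section{The second fundamental form along rel - Proof of Theorem \ref{T:Structure}}\label{S:Rel}

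Let $(X_t,\omega_t)$ be a holomorphic curve in $\cM$ along which the absolute periods are constant. Fix a Weierstrass point $W$ and set $u=\int_W\omega_t$. This function is well-defined up to constants that do not depend on $t$. Therefore the coordinates $(u,t)$ define commuting vector fields $\partial_u$ and $\partial_t$ on the total space of the family, away from the zeros. The involution $J$ negates $\partial_u$ and preserves $\partial_t$.

The \emph{velocity} of a zero $z$ is $x_z=\frac{d}{dt}u(z)$. Notice that $x_{Jz}=-x_z$, so zeros fixed by $J$ have velocity zero. Near $z$, a dot will denote the derivative in $t$ with $v^{1/n_z}$ held fixed. For any function $\Phi$,
\begin{equation}\label{E:Chain}
\Phi_u=\Phi_v,\qquad \Phi_t=\dot\Phi-x_z\Phi_v.
\end{equation}
For holomorphic one-forms $\eta$ and $\eta'$, define
\begin{equation}\label{E:B}
\begin{split}
B(\eta,\eta')&=\sum_zx_z\Res_z\frac{\eta\eta'}{\omega}\\
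&=2\sum_{(z,\alpha)\in I}n_zx_z\,\alpha(1-\alpha)\,c_{z,\alpha}(\eta)\,c_{z,1-\alpha}(\eta').
\end{split}
\end{equation}

\begin{lem}\label{L:B}
Let $\nabla$ be the Gauss-Manin derivative in $t$. Up to a nonzero universal constant, $B(\eta,\eta')$ is the symplectic pairing of $\nabla\eta$ with $\eta'$. In particular, symplectically orthogonal summands are $B$-orthogonal.

The radical of $B$ consists of the $\eta$ for which $\eta/\omega$ is holomorphic at every zero of nonzero velocity.
\end{lem}
\begin{proof}
Let $\eta$ vary holomorphically with $t$ and set $\Phi=\int_W\eta$. The differential $d\Phi_t$ on $X_t$ is of the second kind and represents $\nabla\eta$. By \eqref{E:Chain}, $\Phi_t$ has the same principal part at $z$ as $-x_z\eta/\omega$, and it is holomorphic away from the zeros. The first claim is now Riemann's bilinear relation. The description of the radical follows from \eqref{E:B} and Lemma \ref{L:Coordinates}.
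\end{proof}

Fix an embedding $\sigma$ of $\bk(\cM)$ other than the inclusion. Let $\omega_\sigma$ be a local holomorphic frame of $(\bT^\sigma)^{1,0}$, and set
\[ \Phi=\int_W\omega_\sigma,\qquad f=\frac{\omega_\sigma}{\omega}=\Phi_u. \]
The function $f$ is nonconstant and descends to $X/J$.

\begin{lem}\label{L:Rigid}
If $(X_0,\omega_0)$ is primitive and $B(\omega_\sigma,\omega_\sigma)=0$ for all $t$, then the curve $(X_t,\omega_t)$ is constant.
\end{lem}
\begin{proof}
By Lemma \ref{L:B}, $\nabla\omega_\sigma$ is a multiple of $\omega_\sigma$. After rescaling, the periods of $\omega_\sigma$ are constant and $\Phi_t$ is single-valued. The same lemma shows that $\omega_\sigma$ lies in the radical of $B$. So $\Phi_t=\dot\Phi-x_zf$ is holomorphic at every zero, and hence is constant on each $X_t$. Therefore $f_t=0$ and $f_{ut}=0$.

It follows that the image of $(f,f_u)$ is a plane curve that does not depend on $t$. Let $C$ be its smooth projective model. The form $\omega_t=df/f_u$ is the pullback of a fixed form on $C$. By primitivity, $X_0\to C$ is an isomorphism. Thus $C$ has genus $g$, and $X_t\to C$ is an isomorphism for all $t$.
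\end{proof}

\begin{cor}\label{C:RelOne}
$\cM$ has rel one, and $B(\omega_\sigma,\omega_\sigma)\not\equiv0$ in the rel direction.
\end{cor}
\begin{proof}
The quantity $B(\omega_\sigma,\omega_\sigma)$ is a linear function of the rel vector $(x_z)$ and varies holomorphically on $\cM$. If either claim failed, then near almost every point there would be a nowhere zero holomorphic rel vector field in its kernel. An integral curve through a primitive surface would contradict Lemma \ref{L:Rigid}.
\end{proof}

From now on, $(x_z)$ is a fixed real vector spanning the rel of $\cM$, and $t$ is the time of the local flow that it generates. We call $|x_z|$ the \emph{speed} of $z$. With this convention $B$ has weight one.

\begin{prop}\label{P:Half}
$\deg\bT^\sigma=\frac12$.
\end{prop}
\begin{proof}
The restriction of $B$ is a nonzero tame section of $((\bT^\sigma)^{1,0})^{-2}$ of weight one. By Proposition \ref{P:Degree}, $\deg\bT^\sigma\leq\frac12$.

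Let $\bV$ be the symplectic complement of $\bT\oplus\bT^\sigma$. Let $I_0\subseteq I$ consist of the pairs $(z,\alpha)$ with $x_z=0$, and let $I_1$ be its complement. Let $s$ be the determinant on $\bV^{1,0}$ of the quadratic form
\[ B'=B+\sum_{i\in I_0}c_i^2. \]
It is a tame section of $(\det\bV^{1,0})^{-2}$.

Consider a point where $B(\omega_\sigma,\omega_\sigma)\neq0$. The radical $N$ of $B$ on $H^{1,0}_0$ is then contained in $\bV^{1,0}$. It is cut out by $(c_i)_{i\in I_1}$, so $(c_i)_{i\in I_0}$ are coordinates on it. Let $N'\subseteq\bV^{1,0}$ be the common kernel of $(c_i)_{i\in I_0}$. Then $\bV^{1,0}=N\oplus N'$ is a $B'$-orthogonal sum, and $\dim N'=|I_1|-1$. The form $B'$ equals $\sum_{I_0}c_i^2$ on $N$ and $B$ on $N'$, and both restrictions are nondegenerate. Therefore $s\not\equiv0$, and its weight is
\[ 2\sum_{I_0}\alpha+|I_1|-1=2\sum_I\alpha-1. \]
The equality holds because $I_1$ is symmetric under $\alpha\mapsto1-\alpha$. By Proposition \ref{P:Degree}, $\deg\bV\leq\sum_I\alpha-\frac12$. Since $\deg\bT^\sigma+\deg\bV=\sum_I\alpha$ by Lemma \ref{L:Coordinates}, we get $\deg\bT^\sigma\geq\frac12$.
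\end{proof}

\begin{cor}\label{C:Vanishing}
For every zero $z$ and every $\alpha<\frac12$, $c_{z,\alpha}(\omega_\sigma)\equiv0$. Moreover, there is a zero $z_0$ of nonzero speed with $c_{z_0,1/2}(\omega_\sigma)\not\equiv0$, and each ratio $c_{z,1/2}(\omega_\sigma)/c_{z_0,1/2}(\omega_\sigma)$ is constant. The open set $\cM^\circ$ where $c_{z_0,1/2}(\omega_\sigma)\neq0$ contains almost every orbit.
\end{cor}
\begin{proof}
The first claim follows from Propositions \ref{P:Degree} and \ref{P:Half}, applied to the restriction of $c_{z,\alpha}$ to $(\bT^\sigma)^{1,0}$. Consequently, for any two nontrivial embeddings,
\begin{equation}\label{E:BHalf}
B(\omega_\sigma,\omega_{\sigma'})=\frac12\sum_{z\in Z}n_zx_z\,c_{z,1/2}(\omega_\sigma)\,c_{z,1/2}(\omega_{\sigma'}).
\end{equation}
So $z_0$ exists by Corollary \ref{C:RelOne}. The remaining claims are the equality case of Proposition \ref{P:Degree}.
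\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Structure}:]
The first two claims are Corollary \ref{C:RelOne} and Proposition \ref{P:Half}. At a general point, the $(d-1)\times(d-1)$ matrix \eqref{E:BHalf} is diagonal and invertible. Its rank is at most the number of $z\in Z$ with $n_z$ even. Each such $z$ gives two zeros of $\omega$ of odd order.
\end{proof}

\section{Functions that are constant along rel}\label{S:Invariant}

This section proves the following statement, which will eliminate constants of integration.

\begin{prop}\label{P:Invariant}
Let $h$ be a meromorphic function on $\cM$ of weight $\beta\neq0$ that is holomorphic on $\cM^\circ$. If $\dot h=0$, then $h=0$.
\end{prop}
\begin{proof}
The polar divisor of $h$ is invariant under the rel flow. Since $\dim\cM=3$, it is transverse to the orbits at its smooth points. If it were nonempty, it would meet the orbits of an open set of surfaces, contrary to Corollary \ref{C:Vanishing}. So $h$ is holomorphic. Suppose that $h\neq0$.

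For $y=(X,\omega)\in\cM$, define a function $H_y$ on the symplectic bases $(a,b)$ of $\bT_y$ by $H_y(a,b)=|h(Ay)|$. Here $A\in\mathrm{GL}^+(2,\bR)$ carries $(\mathrm{Re}\,\omega,\mathrm{Im}\,\omega)$ to $(a,b)$. The choice of lift of $A$ does not matter, since $|h|$ is rotation invariant. The function $H_y$ is preserved by parallel transport along orbits. It is also preserved along rel leaves, because $A$ sends rel leaves to rel leaves. These directions span the tangent space, so $H_y$ is preserved by all parallel transport.

Let $\Gamma\subseteq\mathrm{SL}(2,\bR)$ be the stabilizer of $H_y$. It is closed and contains the monodromy of $\bT$. The period map sends the unit area locus equivariantly to the quotient of $\mathrm{SL}(2,\bR)$ by $\Gamma$, which therefore carries an invariant probability measure. By the Borel density theorem, $\Gamma$ is $\mathrm{SL}(2,\bR)$ or a lattice. In the first case $\log|h|+\frac\beta2\log(\mathrm{area})$ is constant. This is impossible, since $\log(1-|\zeta|^2)$ is not harmonic.

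So $\Gamma$ is a lattice. Passing to a finite index subgroup and a finite cover of $\cM$, we may assume that it is torsion-free. The period map of $\bT$ is then a holomorphic map from $\cM$ to the finite area hyperbolic surface $\Gamma\backslash\bH$. It is algebraic by the big Picard theorem, so its fibers are quasi-projective.

Along a fiber the monodromy of $\bT$ is trivial, and hence so is that of its Galois conjugate $\bT^\sigma$. The period map of $\bT^\sigma$ is therefore a single-valued holomorphic map from the fiber to a half-plane, and must be locally constant. Rel leaves lie in fibers, so $\nabla\omega_\sigma$ is a multiple of $\omega_\sigma$. By Lemma \ref{L:B}, this contradicts Corollary \ref{C:RelOne}.
\end{proof}

\section{A wave equation}\label{S:Wave}

On $\cM^\circ$, normalize $\omega_\sigma$ so that $c_{z_0,1/2}(\omega_\sigma)=1$. We abbreviate $c_{z,\alpha}(\omega_\sigma)$ to $c_{z,\alpha}$, which is now a meromorphic function on $\cM$ of weight $\alpha-\frac12$. By Corollary \ref{C:Vanishing}, near each zero
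\begin{equation}\label{E:Expansion}
\Phi=\Phi(z)+a_zv^{1/2}+\sum_{\alpha>1/2}c_{z,\alpha}v^\alpha,
\end{equation}
where $a_z$ is a constant, possibly zero.

By \eqref{E:BHalf} and Corollary \ref{C:RelOne}, the symplectic pairing of $\nabla\omega_\sigma$ with $\omega_\sigma$ is a nonzero constant. Differentiating, we see that $\nabla^2\omega_\sigma$ pairs trivially with $\omega_\sigma$. Since $\bT^\sigma$ is two-dimensional, there is a holomorphic function $U$ on $\cM^\circ$ with
\begin{equation}\label{E:PF}
\nabla^2\omega_\sigma+U\omega_\sigma=0.
\end{equation}

We will identify $Z$ with its image in $X/J$. Let $k_z\geq0$ be the order of the pole of $f:X/J\to\mathbb P^1$ at $z$, on a general surface in $\cM^\circ$. Call $z$ \emph{active} if $k_z>0$. For example, $z_0$ is active.

\begin{lem}\label{L:F}
For each $z\in Z$ we have $k_z\leq e_z/4$. On each surface in $\cM^\circ$ there is a rational function $F$ on $X/J$, holomorphic off $Z$, so that
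\[ (\Phi_{tt}+U\Phi)\,\omega=dF. \]
For each $z\in Z$, the function $F-x_z^2f$ is holomorphic at $z$. Either it is constant or its local degree at $z$ is greater than $e_z/4$.
\end{lem}
\begin{proof}
By \eqref{E:Expansion}, $f=O(|v|^{-1/2})$. This gives the first claim, since $v^{2/e_z}$ is a local coordinate on $X/J$.

By \eqref{E:PF}, the function $G=\Phi_{tt}+U\Phi$ is single-valued. It is holomorphic away from the zeros and is negated by $J$. Near $z$, \eqref{E:Chain} gives
\begin{equation}\label{E:G}
G=x_z^2\Phi_{vv}-2x_z\dot\Phi_v+\ddot\Phi+U\Phi.
\end{equation}
Therefore $G\omega=x_z^2\,df+dR_z$, where
\[ R_z=-2x_z\sum_{\alpha>1/2}\dot c_{z,\alpha}v^\alpha+\int_0^v(\ddot\Phi+U\Phi)\,dv. \]
There is no $v^{1/2}$ term because $a_z$ is constant. So $R_z$ is holomorphic and is $o(|v|^{1/2})$.

It follows that $G\omega$ descends to a meromorphic one-form on the sphere without residues. Let $F$ be a primitive of it. Near $z$, the function $F-x_z^2f$ is $R_z$ plus a constant, as desired.
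\end{proof}

The main result of the section is the following.

\begin{prop}\label{P:OneSpeed}
If all active zeros have the same speed, then $\cM$ lies in $\cH(1,1)$.
\end{prop}
\begin{proof}
Rescale the rel vector so that the common speed, which is that of $z_0$, is one. By Lemma \ref{L:F}, $F-f$ has no poles. So $dF=df$, that is,
\[ \Phi_{tt}+U\Phi=\Phi_{uu}. \]
By \eqref{E:G}, near any zero $z$ this reads
\begin{equation}\label{E:Local}
(x_z^2-1)\Phi_{vv}-2x_z\dot\Phi_v+\ddot\Phi+U\Phi=0.
\end{equation}

\begin{sublem}
Every zero has speed one.
\end{sublem}
\begin{proof}
By Corollary \ref{C:LinInd}, there is a least $\alpha\in\frac1{n_z}+\bZ_{\geq0}$ with $c_{z,\alpha}\not\equiv0$. The coefficient of $v^{\alpha-2}$ in \eqref{E:Local} is $(x_z^2-1)\alpha(\alpha-1)c_{z,\alpha}$. Since $\alpha$ is not an integer, $x_z^2=1$.
\end{proof}

In particular, $J$ fixes no zero, and we may choose $Z$ so that $x_z=1$ for all $z\in Z$. For $\alpha>0$, the coefficient of $v^\alpha$ in \eqref{E:Local} then gives
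\begin{equation}\label{E:Transport}
2(\alpha+1)\,\dot c_{z,\alpha+1}=\ddot c_{z,\alpha}+Uc_{z,\alpha}.
\end{equation}

\begin{sublem}\label{SL:Leading}
Fix $0<\rho<1$. The functions $c_{z,\rho}$ on $\cM^\circ$, for $z\in Z$ with $n_z\rho\in\bZ$, are linearly independent over $\bC$.
\end{sublem}
\begin{proof}
Given constants $\lambda_z$, set $h_k=\sum\lambda_zc_{z,\rho+k}$, and suppose that $h_0=0$. If $h_k=0$, then $\dot h_{k+1}=0$ by \eqref{E:Transport}. The weight of $h_{k+1}$ is $\rho+k+\frac12$, so $h_{k+1}=0$ by Proposition \ref{P:Invariant}. By induction every $h_k$ vanishes. Evaluating at a primitive surface, Corollary \ref{C:LinInd} shows that every $\lambda_z$ is zero.
\end{proof}

If $n_z>2$, then $c_{z,1/n_z}=0$ by \eqref{E:Expansion}, which contradicts Sublemma \ref{SL:Leading}. So every zero is simple. The functions $c_{z,1/2}=a_z$ are constant and linearly independent, so $|Z|=1$.
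\end{proof}

\section{Counting ramification - Proof of Theorems \ref{T:Main}, \ref{T:GenusZero}, and \ref{T:AlgPrim}}\label{S:Proofs}

We begin with a criterion for the hypothesis of Proposition \ref{P:OneSpeed}, in the notation of the previous section.

\begin{lem}\label{L:Count}
If all but at most one of the active elements of $Z$ have the same speed, then all of them do.
\end{lem}
\begin{proof}
Suppose not. Then there is an active $z\in Z$ so that the other active elements form a nonempty set $Z'$ with a common speed $y\neq|x_z|$. Set $k'=\sum_{w\in Z'}k_w$. We apply Lemma \ref{L:F} on a general surface.

The function $F-x_z^2f$ has a pole of order exactly $k_w$ at each $w\in Z'$, and no other poles. So its degree is $k'$. Its local degree at $z$ exceeds $k_z$, and hence $k'>k_z$.

The only pole of $F-y^2f$ is $z$, so it is a polynomial of degree $k_z$ in a suitable coordinate. Its derivative has $k_z-1$ zeros and vanishes to order at least $k_w$ at each $w\in Z'$. Hence $k'\leq k_z-1$, a contradiction.
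\end{proof}

\begin{proof}[Proof of Theorem \ref{T:GenusZero}:]
We may assume that the holonomy double cover is not a torus cover. It then covers a primitive surface $(X,\omega)$ of genus at least two. Rank is unchanged by translation coverings, so the orbit closure $\cM$ of $(X,\omega)$ has rank one. We may assume that $(X,\omega)$ is not Veech.

A curve of genus at least two that is covered by a hyperelliptic curve is hyperelliptic, and the covering descends to the quotient spheres. A cone point of angle $e\pi$ on $X/J$ has a preimage whose angle is a multiple of $e\pi$. The three hypotheses bound the number of zeros with $e\geq4$, with $2\mid e$, and with $4\mid e$ respectively. So each of them is inherited by $X/J$.

The zero $z_0$ of Corollary \ref{C:Vanishing} has $4\mid e_{z_0}$, which is impossible in case \eqref{I:None}. In case \eqref{I:Two}, at most two elements of $Z$ are active, since $k_z\leq e_z/4$. In case \eqref{I:One}, all but one element of $Z$ is fixed by $J$ and so has speed zero. In both of these cases, Lemma \ref{L:Count} and Proposition \ref{P:OneSpeed} show that $\cM$ lies in $\cH(1,1)$. By McMullen \cite{Mc07}, a three-dimensional orbit closure in this stratum is an eigenform locus.
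\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main} and Corollary \ref{C:Main}:]
If the rank is at least two, then the third alternative holds by \cite[Theorem 1.5 and Corollary 1.6]{Ap21}. Suppose that the rank is one. A surface in a hyperelliptic component is a double cover of a genus zero surface with at most two zeros (Lanneau \cite{La}). So in all cases $(X,\omega)$ covers the holonomy double cover of such a genus zero surface, and Theorem \ref{T:GenusZero} \eqref{I:Two} applies.

For the corollary, let $(S,q)$ be a genus zero surface with at most two zeros that is not a nontrivial cover. In the third alternative its orbit is dense. In the other two, the covering descends to the quotient spheres and so has degree one. Hence either $(X,\omega)$ is Veech or $(S,q)\in\cQ(2,-1^6)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:AlgPrim}:]
By Wright \cite{Wr}, the product of the rank and the degree of the field of definition is at most the genus, and this field is unchanged by translation coverings. So an algebraically primitive surface is primitive and has a rank one orbit closure $\cM$. Suppose that it is hyperelliptic and not Veech. We will show that $g=2$.

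The $g-1$ forms $\omega_\sigma$ span $H^{1,0}_0$. By Lemma \ref{L:Coordinates} and Corollary \ref{C:Vanishing}, $I$ contains no pair with $\alpha<\frac12$. So all zeros of $\omega$ are simple.

Fix a general surface in $\cM$, and let $E$ be the space of rational functions on $X/J$ with at most simple poles on $Z$, taken modulo constants. The functions $\omega_\sigma/\omega$ are a basis of $E$. Write $f\in E$ as $\sum_{w\in Z}f_w$, where $f_w$ has no pole except at $w$. When $f=\omega_\sigma/\omega$, the function $F$ of Lemma \ref{L:F} is $\sum x_w^2f_w$. That lemma says that, for each $z\in Z$,
\[ \sum_{w\neq z}(x_w^2-x_z^2)\,df_w\quad\text{vanishes at } z. \]
This condition is linear in $f$, so it holds on all of $E$. Apply it to a M\"obius transformation with its pole at $w\neq z$. Such a map has no critical points, so $x_w^2=x_z^2$. Therefore all zeros have the same speed, and $g=2$ by Proposition \ref{P:OneSpeed}.
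\end{proof}

\end{document}
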